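\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cone}{\mathrm{Cone}}

\begin{document}

\title{On the Fukaya category of a hyperplane section}
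\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich conjectured that the quantum cohomology of a closed symplectic manifold $X$ is the Hochschild cohomology of its Fukaya category. We give a method for proving this which needs neither a mirror nor a computation of the $A_\infty$ structure. Suppose that $X$ is monotone, or has sufficiently negative first Chern class, and that a product of positive Dehn twists of $X$ is Hamiltonian isotopic to the identity. We show that on every local factor of quantum cohomology which acts non-trivially on one of the spheres, the spheres split-generate, the Fukaya category is homologically smooth, and the closed--open and open--closed string maps are isomorphisms. We deduce the conjecture for all Fano complete intersections of dimension at least three in projective space, for the vanishing part of a Fano hyperplane section in an arbitrary ambient variety, and for a large class of varieties of general type. In particular, every smooth projective variety of dimension at least two has a double cover which satisfies it.
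\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{She16}, Sheridan computed the Fukaya category of a Fano hypersurface in projective space. He found that it has one `big' component, split-generated by Lagrangian spheres, and several `small' semisimple components. His proof of split-generation rests on the symmetry of the Fermat hypersurface and on an explicit computation of Hochschild cohomology. The present paper shows that the structure of the answer has a geometric cause, which is present in any hyperplane section: the monodromy of a Lefschetz pencil around all of its singular members is trivial.

We state the general result in \S\ref{subsec:irel}, and its consequences in \S\ref{subsec:ifano} and \S\ref{subsec:igt}.

\subsection{Quantum cohomology and Hochschild cohomology}

Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n\ge 4$ which satisfies one of the following conditions:
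\begin{itemize}
\item[(P)] $X$ is simply-connected, and $[\omega]$ is a positive multiple of $c_1$;
\item[(N)] every $A\in\pi_2(X)$ with $\omega(A)>0$ has $c_1(A)\le -n$.
\end{itemize}
In both cases the Fukaya category $\cF(X)$ can be defined by classical methods (see \S\ref{sec:fuk}). We take it to be $\Z/2\Z$-graded, and linear over the Novikov field $\Lambda$. In case (P) it is the monotone Fukaya category of \cite{She16}. There the Novikov parameter can be scaled away, so our results also hold over $\C$.

Let $e\in QH^*(X)$ be a primitive idempotent, so that $e\,QH^*(X)$ is a local factor of quantum cohomology. Through the closed--open string map, $e$ cuts out a summand $\cF_e$ of the split-closed derived Fukaya category. Kontsevich predicted that quantum cohomology is the Hochschild cohomology of the Fukaya category \cite{Kon}. We use the following strong form of this prediction.

\begin{definition}
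We say that \emph{Kontsevich's conjecture holds at $e$} if $\cF_e$ is split-generated by finitely many objects, is homologically smooth and proper, and the maps
\begin{equation}
\CO: e\,QH^*(X)\to HH^*(\cF_e),\qquad \OC: HH_*(\cF_e)\to e\,QH^{*+n}(X)
\end{equation}
are isomorphisms. We say that it \emph{holds for $X$} if it holds at every $e$.
\end{definition}

The conjecture is known in a number of cases. Typically one first identifies a subcategory with a mirror category, as in \cite{She15,She16,GHHPS}, or exploits a large group of symmetries, as in \cite{EL}. One then appeals to a generation theorem \cite{Abo,AFOOO,Gan16,San}. For a general closed symplectic manifold it is not even known whether the Fukaya category is non-zero (compare \cite{HH}).

\subsection{Positive relations}\label{subsec:irel}

\begin{definition}
A \emph{positive relation} in $X$ is a sequence of parametrized Lagrangian spheres $V_1,\ldots,V_m$, with $m\ge1$, such that the product of Dehn twists $\tau_{V_m}\cdots\tau_{V_1}$ is Hamiltonian isotopic to the identity. In case (P), we also ask that the count $w(V_i)$ of Maslov index $2$ discs be independent of $i$.
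\end{definition}

\begin{theorem}\label{thm:main}
Let $V_1,\ldots,V_m$ be a positive relation, and let $e$ be a primitive idempotent such that $\CO^0(e)\in HF^*(V_j,V_j)$ is non-zero for some $j$. Then Kontsevich's conjecture holds at $e$, and $\cF_e$ is split-generated by the summands $eV_1,\ldots,eV_m$.
\end{theorem}

Here is the idea. Each Dehn twist comes with a natural transformation from the identity functor, and we show that its cone is a Yoneda bimodule. Composing $m$ of these gives an endomorphism of the diagonal bimodule whose cone is perfect. Because the product of the twists is trivial, this endomorphism is $\CO(s)$ for a quantum cohomology class $s$. We never compute $s$. It is enough to note that it acts by zero on $V_1$, so it is not invertible, hence is nilpotent, in any local factor which sees $V_1$. On such a factor the diagonal is a summand of the cone of a power of $s$, so it is perfect.

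\begin{remark}\label{rmk:credit}
The use of a positive relation to prove split-generation is due to Seidel \cite{Sei15}, \cite[\S 5]{Sei08}, who obtained nilpotence on objects from a $\Z$-grading. Smith \cite{Smi} adapted it to the monotone setting, where he identified the resulting morphism with the action of a class counting sections, and computed that class for intersections of two quadrics. Natural transformations coming from Lefschetz fibrations were studied in \cite{SeiII}, and versions of the Dehn twist triangle for correspondences and functors are in \cite{WW,MW}. The deduction of the conjecture from smoothness is due to Ganatra \cite{Gan16} and Sanda \cite{San}. Our contribution is to carry out the argument on the diagonal bimodule, where it gives smoothness and hence Hochschild cohomology, and to remove the need to know $s$.
\end{remark}

\subsection{Fano manifolds}\label{subsec:ifano}

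\begin{theorem}\label{thm:fano}
Let $Y$ be a smooth projective variety of dimension at least $3$, and $X\subset Y$ a smooth very ample divisor with $-(K_Y+X)$ ample. Give $X$ its monotone symplectic form. Then Kontsevich's conjecture holds at every $e$ which does not annihilate the vanishing cohomology of $X$, and $\cF_e$ is split-generated by the vanishing cycles of a Lefschetz pencil.
\end{theorem}

No knowledge of the Gromov--Witten invariants or Lagrangians of $Y$ is assumed. The theorem applies, for example, to Fano complete intersections in Grassmannians. For complete intersections in projective space we can treat the remaining factors too.

\begin{theorem}\label{thm:ci}
Let $X$ be a smooth Fano complete intersection in projective space, of dimension $n\ge3$ and index $\iota$, which is not a linear space or a quadric. Then Kontsevich's conjecture holds for $X$. The Fukaya category has one big component, split-generated by vanishing cycles, and $\iota$ small components. Each small component is split-generated by a local system on one fixed monotone Lagrangian torus, and its endomorphism algebra is a Clifford algebra.
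\end{theorem}

The two excluded cases were known (see \cite{EL,Smi,EA}). For hypersurfaces, Theorem \ref{thm:ci} recovers the generation results of \cite{She16} without weak bounding cochains; the tori in that case are due to El Alami \cite{EA}.

\subsection{Varieties of general type}\label{subsec:igt}

In case (N) the quantum product is the cup product, so there is only one local factor, and Theorem \ref{thm:main} gives the whole conjecture.

\begin{theorem}\label{thm:gt}
Let $Y$ be a smooth projective variety, and $A$ an ample line bundle on it. Kontsevich's conjecture holds for the following manifolds $X$, provided that $\dim_\C X\ge 2$. In each case the symplectic form is a K\"ahler form in the class pulled back from $A$.
\begin{enumerate}
\item Any smooth very ample divisor $X\subset Y$ which satisfies \textup{(N)}, and lies in a Lefschetz pencil with at least one singular member.
\item For all sufficiently large $k$, any smooth $X\in|kA-K_Y|$.
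\item For all sufficiently large $k$, the double cover $X\to Y$ with $K_X\cong kA$, branched along any smooth member of $|2(kA-K_Y)|$.
\end{enumerate}
In each case $\cF(X)$ is split-generated by finitely many Lagrangian spheres, and $HH^*(\cF(X))\cong H^*(X;\Lambda)$ as rings.
\end{theorem}

Thus every projective manifold of dimension at least two has a double cover satisfying the conjecture, whatever its fundamental group or Hodge structure may be.

\begin{remark}
Let us say what is not proved. We do not identify $\cF_e$ with a category of matrix factorizations. For a general ambient variety we say nothing about the factors which annihilate the vanishing cohomology, and the conjecture for arbitrary Fano manifolds remains open. Finally, (P) and (N) leave out the range in which spheres of Chern number between $1-n$ and $0$ have positive area. The bound in (N) is used to exclude bubbling, and once more in Lemma \ref{lem:van}.
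\end{remark}

\subsection{Organization of the paper}

In \S\ref{sec:fuk} we collect what we need about the Fukaya category. In \S\ref{sec:bim} we associate bimodule homomorphisms to Lefschetz fibrations, and in \S\ref{sec:cone} we compute their cones. Theorems \ref{thm:main}, \ref{thm:fano} and \ref{thm:gt} are proved in \S\ref{sec:rel}, and Theorem \ref{thm:ci} in \S\ref{sec:ci}.

\section{The Fukaya category}\label{sec:fuk}

\subsection{Conventions}\label{subsec:conv}

Let $\Lambda$ be the Novikov field over $\C$, with variable $T$, valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. Curves are weighted by $T$ to the power of their topological energy. Objects are closed oriented spin Lagrangians with a $\C^*$-local system, subject to a condition stated below. As usual we fix a countable set of them. It is arbitrary, except that it should contain the objects we construct.

In case (P) the objects are monotone. For each value $w$ of the count of Maslov index $2$ discs, we have the category $\cF(X)_w$ of \cite[\S 2]{She16}.

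In case (N) we require that $\mu(A)\le 1-n$ for all $A\in\pi_2(X,L)$ of positive area. Every Lagrangian sphere has this property. A simple holomorphic sphere has expected dimension $2n+2c_1-6\le-6$, and a simple disc has expected dimension $n+\mu-3\le-2$. The existence of a non-constant sphere or disc implies that of a simple one (for discs, see \cite{Laz}). So a generic family of almost-complex structures with at most five parameters has no non-constant spheres, and a generic path has no non-constant discs.

In this case we fix one generic almost-complex structure along the boundaries of our domains. We let it vary only along the strip-like ends, and in the fibrations of \S\ref{sec:bim}, in generic families with at most five parameters which do not depend on the number of boundary punctures. Transversality on stable domains is achieved with the Hamiltonian term. Then no bubbling occurs, $QH^*(X)=H^*(X;\Lambda)$, and the constructions of \cite[\S 2]{She16} go through with $w=0$.

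\subsection{String maps}

Write $\cF:=\cF(X)_w$, and let $\cG\subset\cF$ be a full subcategory. We use the following facts.
\begin{itemize}
\item[(F1)] $\CO:QH^*(X)\to HH^*(\cG)$ is a unital algebra homomorphism, and $\OC$ is a homomorphism of $QH^*(X)$-modules \cite[Propositions 2.1 and 2.2, Lemma 2.3]{She16}.
\item[(F2)] There is an isomorphism $HH^*(\cG)\cong HH_*(\cG)^\vee[-n]$ under which $\CO$ is the transpose of $\OC$ \cite[Proposition 2.6]{She16}.
\item[(F3)] If $\alpha\in\OC(HH_*(\cG))$, then for every object $K$ of $\cF$, the endomorphism $\CO^0(\alpha)$ of $K$ factors through a twisted complex over $\cG$. This is \cite[Lemma 2.15]{She16}, combined with the proof of \cite[Lemma 1.4]{Abo}.
\item[(F4)] $\OC$ takes the Mukai pairing to the intersection pairing, up to a sign. This is proved in \cite[Appendix B]{Gan16}, in the monotone case and in the absence of bubbling.
\item[(F5)] In case (P), $\OC^0(e_L)$ is the sum of $PD(L)$ and terms of lower degree, where $e_L$ is the unit of $L$ \cite[Lemma 2.14]{She16}.
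\end{itemize}
An idempotent $e$ splits each object $L$ as $eL\oplus(1-e)L$. This gives an orthogonal decomposition of $D^\pi\cG$, and of its Hochschild invariants (see \cite{San}). We write $\cG_e$ for the summand corresponding to $e$. If $e$ is primitive, then $\cF_e$ can be non-zero for only one value of $w$ \cite[Proposition 2.9]{She16}.

A bimodule is \emph{perfect} if it is split-generated by the Yoneda bimodules
\begin{equation}
\cY(V,W):(K,L)\mapsto CF^*(K,V)\otimes CF^*(W,L).
\end{equation}
A category is \emph{smooth} if its diagonal bimodule $\Delta$ is perfect. We include the short proof of the next result, because we need it for one local factor at a time.

\begin{proposition}[Ganatra \cite{Gan16}, Sanda \cite{San}]\label{prop:auto}
Let $e$ be a primitive idempotent. Suppose that $\cG_e$ is non-zero, smooth, and split-generated by finitely many objects. Then $\cG_e$ split-generates $\cF_e$, and Kontsevich's conjecture holds at $e$.
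\end{proposition}

\begin{proof}
The category $\cG_e$ is smooth and proper, so its Mukai pairing is perfect \cite{Shk}. By (F4), $\OC$ is injective on $HH_*(\cG_e)$, and the intersection pairing is non-degenerate on its image $I$. By (F1), $I$ is an ideal of $e\,QH^*(X)$. It is non-zero by (F2), because $HH^*(\cG_e)$ contains a non-zero unit.

As quantum cohomology is a Frobenius algebra, $e\,QH^*(X)=I\oplus I^\perp$ is a direct sum of ideals. Since $e$ is primitive, $I=e\,QH^*(X)$. So $\OC$ is an isomorphism, and by (F2) so is $\CO$. By (F3) with $\alpha=e$, every object $eK$ is split-generated by $\cG_e$. The remaining claims follow by Morita invariance.
\end{proof}

\section{Lefschetz fibrations and bimodules}\label{sec:bim}

Let $Z:=\R\times[0,1]$, and let $\cG\subset\cF$ be a full subcategory whose objects are spheres.

\begin{definition}
Let $\phi,\psi$ be symplectomorphisms of $X$. A \emph{block from $\phi$ to $\psi$} consists of the following.
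\begin{itemize}
\item A Lefschetz fibration $E\to Z$ with fibre $X$. It carries a closed two-form which is symplectic on the fibres and K\"ahler near the critical points.
\item Flat trivializations of $E$ over a neighbourhood of the lower boundary and over a neighbourhood of the upper boundary of $Z$. These neighbourhoods cover the complement of a disc. The transition function is $\phi$ near $-\infty$, and $\psi$ near $+\infty$.
\end{itemize}
\end{definition}

Add any number of punctures to the two boundary components of $Z$. Label the lower boundary arcs by objects of $\cG$, placed in $E$ by the lower trivialization. Label the upper arcs likewise, using the upper trivialization. We count pseudoholomorphic sections with these boundary conditions, letting the punctures vary, for a consistent choice of perturbation data.

For the flat, translation-invariant block from $\phi$ to $\phi$, we divide by translation. The counts are then the structure maps of a bimodule $\cP_\phi$, with
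\begin{equation}
\cP_\phi(K,L)=CF^*(K,\phi L),\qquad \cP_{\id}=\Delta.
\end{equation}
For fixed $L$, this is the Yoneda module of $\phi L$. For an arbitrary block we do not divide by translation, and obtain an even bimodule pre-homomorphism $\eta_E:\cP_\phi\to\cP_\psi$.

\begin{proposition}\label{prop:block}
The map $\eta_E$ is closed. Its class depends only on the deformation class of $E$, up to a power of $T$. Furthermore:
\begin{enumerate}
\item Concatenation of blocks corresponds to composition.
\item A Hamiltonian isotopy from $\phi$ to $\psi$ gives a block without critical points, for which $\eta_E$ is a quasi-isomorphism.
\item If $\phi=\psi=\id$, then $\eta_E=\CO(s)$ in $\End(\Delta)\cong HH^*(\cG)$, for some even class $s\in QH^*(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Only moduli spaces of dimension at most one are involved. We first exclude bubbling. Note that $E$ is obtained up to homotopy by attaching $(n+1)$-cells to $X$, so $\pi_2(X)\to\pi_2(E)$ is onto.

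In case (P), removing a sphere or disc bubble lowers the index by at least $2$, even if the bubble lies in a singular fibre. So bubbling can only affect the translation-invariant strips which define the differential of $\cP_\phi$. There the discs contribute $w(K)-w(\phi L)=0$, and the spheres are excluded, as in \cite[\S 2.3]{She16}.

In case (N), the smooth fibres contain no bubbles by \S\ref{subsec:conv}. Suppose a singular fibre contains a simple sphere in class $A$, of multiplicity $k\ge0$ at the node. Its proper transform in the blow-up of the node has Chern number $c_1(A)-(n-2)k\le-n$. Such spheres do not exist for generic almost-complex structures.

The remaining boundary points of the one-dimensional moduli spaces come from breaking along strip-like ends. They give the terms of the equation which says that $\eta_E$ is closed. The same analysis in a one-parameter family proves deformation invariance. For (1), move the two blocks apart. In the limit the strip breaks in two, with the boundary punctures distributed between the pieces in all possible ways, and this is the formula for composing bimodule homomorphisms. Part (2) follows by concatenating with the reversed isotopy.

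For (3), the two trivializations combine to trivialize $E$ outside a disc. Stretch the neck along the boundary of that disc, inserting a non-degenerate Hamiltonian. The inner piece defines a class in Hamiltonian Floer cohomology. Let $s\in QH^*(X)$ correspond to it under the isomorphism of \cite{PSS}. The outer piece is the trivial fibration over a strip with an interior puncture. Gluing in the cap which defines that isomorphism replaces the puncture by a marked point constrained to a cycle dual to $s$. The result is the two-pointed closed--open map applied to $s$, which agrees with $\CO(s)$ \cite[\S 2.7]{She16}.
\end{proof}

For a parametrized Lagrangian sphere $V$, Seidel constructs a Lefschetz fibration with a single critical point and monodromy $\tau_V$, which is trivial outside a small neighbourhood of $V$ \cite[\S 1]{Sei03}. For each $\phi$ this gives an \emph{elementary block} from $\phi$ to $\tau_V\phi$, and hence a homomorphism
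\begin{equation}
\eta_V:\cP_\phi\to\cP_{\tau_V\phi}.
\end{equation}
By gluing, $\eta_V$ takes the unit of $M:=\phi L$ to the class $c_M\in HF^*(M,\tau_VM)$ which counts sections of Seidel's fibration over a disc with one boundary puncture.

\section{The cone of a Dehn twist}\label{sec:cone}

We compute the cone of $\eta_V$ by reducing to Seidel's exact triangle in a neighbourhood of the spheres.

\subsection{Reduction to a plumbing}

Let $V_1,\ldots,V_m$ be Lagrangian spheres in $X$, with the same value of $w$. For each $i$, choose a Hamiltonian push-off $V_i'$ which meets $V_i$ transversely in two points. After small Hamiltonian isotopies, all $2m$ spheres meet transversely and without triple points. Their union then has a neighbourhood $U\subset X$ which is a plumbing of disc cotangent bundles. It is a Liouville domain with $c_1(U)=0$, and we write $\lambda$ for its Liouville form.

Choose the twists $\tau_{V_i}$ to be supported in the interior of $U$, and let $\Gamma$ be the group they generate. Let $\cS\subset\cF$ be the full subcategory whose objects are the images of the $V_i$ and $V'_i$ under $\Gamma$. These are simply-connected, hence exact in $U$. Let $\cS^U$ be the corresponding subcategory of the exact Fukaya category of $U$, over $\C$, with its grading reduced modulo $2$.

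For the rest of this section, $\phi\in\Gamma$, $V$ is one of the $V_i$, $V'$ is its push-off, and $\tau:=\tau_V$.

\begin{lemma}\label{lem:filt}
The category $\cS$, the bimodules $\cP_\phi$ and the maps $\eta_V$ can be defined over $\Lambda_0$, in such a way that their reductions modulo $\Lambda_+$ are the corresponding structures on $\cS^U$. The same holds for units and continuation maps.
\end{lemma}

\begin{proof}
The blocks involved are trivial on $X\setminus U$, and exact on the rest. Take all Hamiltonian terms to be supported in the interior of $U$, and all almost-complex structures to be of contact type near $\partial U$. This does not obstruct transversality, because every curve has an end in $U$ and no bubble is contained in a collar of $\partial U$.

Rescale each generator by $T$ to the power of its action in $U$. By Stokes' theorem, a curve $u$ is then counted with weight $T^{a(u)}$, where
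\begin{equation}
a(u)=\int_\Sigma u^*\omega-\int_{\partial\Sigma}u^*\lambda,
\end{equation}
and $\Sigma$ is the part of the domain which is mapped outside $U$. The contact type condition gives $\int_{\partial\Sigma}u^*\lambda\le0$, as in the proof of \cite[Lemma 7.2]{AS}. So $a(u)\ge0$, with equality exactly when $u$ stays in $U$.
\end{proof}

\begin{lemma}\label{lem:van}
The class $c_V\in HF^*(V,\tau V)$ vanishes over $\Lambda_0$.
\end{lemma}

\begin{proof}
As a graded Lagrangian in $U$, we have $\tau V=V[1-n]$. Use a Floer datum given by a Morse function on $V$ with two critical points. Then $CF^*(V,\tau V)$ has two generators, of degrees $n-1$ and $2n-1$. A section inside $U$ which is asymptotic to the generator $x$ has index $|x|$.

Since $V$ is simply-connected, any other section $u$ differs from a section inside $U$ by a class $A\in\pi_2(X)$. It has index $|x|+2c_1(A)$, and $a(u)=\omega(A)$. If $u$ is rigid, then $-n<c_1(A)<0$. In particular $u$ leaves $U$, so $\omega(A)>0$ by the proof of Lemma \ref{lem:filt}. This contradicts both (P) and (N). So there are no rigid sections.
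\end{proof}

\subsection{The exact triangle of bimodules}

By the Yoneda lemma, classes of homomorphisms from $\cY(V,W)$ to a bimodule $\cP$ correspond to elements of $H^*(\cP(V,W))$. The unit in $\cP_\phi(V,\phi^{-1}V)=CF^*(V,V)$ therefore defines a homomorphism
\begin{equation}
\ev:\cY(V,\phi^{-1}V)\to\cP_\phi .
\end{equation}
The composition $\eta_V\circ\ev$ corresponds to $c_V$, so it is nullhomotopic over $\Lambda_0$ by Lemma \ref{lem:van}. Choosing a nullhomotopy extends $\eta_V$ to a homomorphism
\begin{equation}
\rho:\Cone(\ev)\to\cP_{\tau\phi}
\end{equation}
of bimodules over $\Lambda_0$.

We recall Seidel's theorem \cite[Theorem 17.16 and Corollary 17.17]{Sei08}. For an object $M$ of $\cS^U$, the algebraic twist $T_VM$ is defined by the exact triangle
\begin{equation}\label{eqn:tri}
HF^*(V,M)\otimes V\longrightarrow M\xrightarrow{\ \can\ }T_VM\xrightarrow{\ \partial\ }HF^*(V,M)\otimes V[1].
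\end{equation}
The theorem provides an isomorphism $\alpha_M:T_VM\to\tau M$ with $\alpha_M\circ\can=c_M$. The functor $T_V$ is an autoequivalence, because $V$ is spherical \cite[\S 5]{Sei08}. The next lemma shows that we need not match our nullhomotopy with the one used by Seidel.

\begin{lemma}\label{lem:exact}
The reduction of $\rho$ modulo $\Lambda_+$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We work in $D^\pi\cS^U$. Fix the second argument $L$, and put $M:=\phi L$. Then $\rho$ becomes a morphism $\rho_M:T_VM\to\tau M$ with $\rho_M\circ\can=c_M$. These morphisms form a natural transformation between two fully faithful functors of $L$. The graded endomorphism ring of each object of $\cS^U$ is the local ring $H^*(S^n)$.

Suppose first that $M$ is not isomorphic to a shift of $V$. Then $T_VM$ is indecomposable, and is not a shift of $V$ either. The morphism $\alpha_M^{-1}\rho_M-1$ vanishes when precomposed with $\can$. By \eqref{eqn:tri}, it has the form $g\circ\partial$. Now $\partial\circ g$ is an endomorphism of a finite sum of shifts of $V$, so it is a matrix over $H^*(S^n)$. None of its entries is invertible, since an invertible entry would make a shift of $V$ a summand of $T_VM$. Thus $\partial g$ is nilpotent, hence so is $g\partial$, and $\rho_M=\alpha_M(1+g\partial)$ is invertible.

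This applies to $M=V'$. Indeed, a general cotangent fibre of $V'$ in the plumbing meets $V'$ once and misses $V$, so $V'$ is not isomorphic to a shift of $V$. Moreover $HF^*(V',V)\neq0$ in $U$. This is because a loop which runs from one intersection point to the other along $V$, and back along $V'$, is not contractible in $U$, so there are no strips.

Now suppose that $M$ is isomorphic to a shift of $V$. For $f\in HF^*(V',M)$, naturality gives $\rho_M\circ T_V(f)=\tau(f)\circ\rho_{V'}$. Hence composition with $\rho_M$ is a bijection
\begin{equation}
\Hom^*(T_VV',T_VM)\to\Hom^*(T_VV',\tau M)
\end{equation}
between non-zero spaces. Both $T_VM$ and $\tau M$ are shifts of $V$, so we may regard $\rho_M$ as an element of $H^*(S^n)$. We have just shown that it is not nilpotent, so it is invertible.
\end{proof}

\begin{proposition}\label{prop:cone}
Over $\Lambda$, there is an exact triangle of bimodules over $\cS$,
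\begin{equation}
\cY(V,\phi^{-1}V)\longrightarrow\cP_\phi\xrightarrow{\ \eta_V\ }\cP_{\tau\phi}\longrightarrow\cY(V,\phi^{-1}V)[1].
\end{equation}
In particular, $\tau L$ lies in the triangulated category generated by $V$ and $L$.
\end{proposition}

\begin{proof}
For each pair of objects, the cone of $\rho$ is a $\Z/2\Z$-graded complex of free $\Lambda_0$-modules of finite rank. By Lemma \ref{lem:exact}, its reduction modulo $\Lambda_+$ has a contracting homotopy. Lift this homotopy to a map $h$ over $\Lambda_0$. Then $dh+hd$ is congruent to the identity, so it is invertible, and the complex is acyclic. For the last claim, take $\phi=\id$ and fix the second argument to be $L$.
\end{proof}

\section{Positive relations}\label{sec:rel}

\subsection{Smoothness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A cyclic permutation of a positive relation is again one, so we may assume that $j=1$. Moving the spheres by Hamiltonian isotopies also preserves the relation, so we are in the situation of \S\ref{sec:cone}. Put $\phi_i:=\tau_{V_i}\cdots\tau_{V_1}$, and consider the composition of bimodule homomorphisms over $\cS$,
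\begin{equation}\label{eqn:comp}
\Delta\xrightarrow{\eta_{V_1}}\cP_{\phi_1}\xrightarrow{\eta_{V_2}}\cdots\xrightarrow{\eta_{V_m}}\cP_{\phi_m}\xrightarrow{\ \simeq\ }\Delta .
\end{equation}
The last map comes from a Hamiltonian isotopy from $\phi_m$ to the identity. By Proposition \ref{prop:block}, the composition is $\CO(s)$ for an even class $s\in QH^*(X)$. By Proposition \ref{prop:cone} and the octahedral axiom, the cone of $\CO(s)$ is an iterated extension of $m$ shifted Yoneda bimodules. So it is perfect.

The first map in \eqref{eqn:comp} kills the unit of $V_1$, by Lemma \ref{lem:van}. Hence $\CO^0(s)=0$ in $HF^*(V_1,V_1)$. If $es$ were invertible in $e\,QH^*(X)$, it would follow that $\CO^0(e)=0$ on $V_1$, contrary to hypothesis. Since $e\,QH^*(X)$ is a finite-dimensional local algebra, we conclude that $es^k=0$ for some $k$.

The cone of $\CO(s^k)$ is an iterated extension of $k$ copies of the cone of $\CO(s)$, so it is perfect. Its summand cut out by $e$ is the cone of the zero endomorphism of $e\Delta$, namely $e\Delta\oplus e\Delta[1]$. Hence $e\Delta$ is perfect, which says that $\cS_e$ is smooth.

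By the last claim of Proposition \ref{prop:cone}, and its counterpart for inverse twists obtained by rotating the triangle, $\cS_e$ is split-generated by the $eV_i$. It is non-zero because $eV_1\neq0$. The theorem now follows from Proposition \ref{prop:auto}.
\end{proof}

\subsection{Lefschetz pencils}

We recall the source of positive relations. Let $f:\mathcal X\to\CP1$ be a holomorphic map from a compact K\"ahler manifold, whose critical points are non-degenerate and lie in distinct fibres. Let $X$ be a smooth fibre. By the symplectic Picard--Lefschetz theorem, the monodromy around each critical value is Hamiltonian isotopic to the Dehn twist in the vanishing cycle (see \cite[\S 1]{Sei03}, \cite{WW}). A loop around all of the critical values bounds a disc of regular values, so its monodromy is Hamiltonian. Hence the product of the twists in a distinguished basis of vanishing cycles is Hamiltonian isotopic to the identity.

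This applies to the total space $\mathcal X\subset Y\times\CP1$ of a Lefschetz pencil of very ample divisors, for any K\"ahler form on $Y$. The dual variety is irreducible, so any two vanishing cycles are related by a symplectomorphism of $X$. In particular they have the same value of $w$. So if the pencil has a singular member, its vanishing cycles form a positive relation.

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Choose a K\"ahler form on $Y$ in the class $-(K_Y+X)$. Its restriction to $X$ is monotone, and $X$ is Fano, hence simply-connected. So (P) holds. The classes $PD(V_i)$ of the vanishing cycles span the vanishing cohomology, and the intersection form is non-degenerate on it by the hard Lefschetz theorem.

By Theorem \ref{thm:main}, it suffices to show that if $eV_i=0$ for all $i$, then $e\star PD(V_i)=0$ for all $i$. Fix $i$ with $PD(V_i)\ne0$, and choose $j$ with $V_i\cdot V_j\neq0$. By Proposition \ref{prop:cone}, $e$ also kills $L:=\tau_{V_i}V_j$. So by (F1), $e$ annihilates both $\OC^0(e_{V_j})$ and $\OC^0(e_L)$. The second of these classes is the image of the first under $\tau_{V_i}$, which acts trivially on cohomology outside the middle degree. By (F5) and the Picard--Lefschetz formula, their difference is $\pm(V_i\cdot V_j)\,PD(V_i)$. The claim follows.
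\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gt}]
In case (N) the only primitive idempotent is the unit. A Lagrangian sphere bounds no holomorphic discs, so its Floer cohomology is $H^*(S^n;\Lambda)\neq0$. By Theorem \ref{thm:main}, it is therefore enough to verify (N) and to find a positive relation. This proves (1).

In (2) and (3) we have $c_1(X)=-k[\omega]$ with $[\omega]$ integral, so (N) holds once $k\ge n$. For large $k$, the bundle $B:=kA-K_Y$ is a tensor product of two very ample bundles. The singular members of $|B|$ then form a hypersurface, whose general point has a single node, and the same holds for $|2B|$. So (2) is a special case of (1).

For (3), a general conic in $|2B|$ defines a smooth divisor in $Y\times\CP1$ of class $(2B,2)$. Let $\mathcal X$ be the double cover of $Y\times\CP1$ branched along it. The critical points of $\mathcal X\to\CP1$ lie over the nodes of the singular members. So they exist, are non-degenerate, and lie in distinct fibres. The pullback of $A\boxtimes\mathcal O(1)$ to $\mathcal X$ is ample, and supplies the K\"ahler form. By Moser's theorem, a smooth fibre is symplectomorphic to $X$.
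\end{proof}

\section{Fano complete intersections}\label{sec:ci}

Let $X\subset\CP N$ be as in Theorem \ref{thm:ci}, cut out by equations of degrees $d_1,\ldots,d_r\ge2$. Thus $N=n+r$ and $\iota=N+1-\sum_i d_i$. Put $D:=\prod_i d_i^{d_i}$. In this section we suppress powers of $T$.

\subsection{The big component}

\begin{lemma}\label{lem:qh}
The ring $QH^*(X)$ is a product of $\iota$ copies of $\Lambda$ and one further local factor. The latter contains the primitive cohomology, and its even part has rank at least $2$.
\end{lemma}

\begin{proof}
Let $P$ be the hyperplane class. Put $x:=P$ if $\iota\ge2$, and $x:=P+\prod_i d_i!$ if $\iota=1$. By \cite{Giv}, the classes restricted from $\CP N$ form the subalgebra
\begin{equation}
R=\Lambda[x]/\big(x^{n+1-\iota}(x^\iota-D)\big).
\end{equation}
Here $n+1-\iota=\sum_i(d_i-1)\ge2$.

The monodromy group acts by ring automorphisms and fixes $R$. It acts absolutely irreducibly on the primitive cohomology, which has rank at least $2$. So $R$ acts on the primitive cohomology through a character $\chi$.

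The product of two primitive classes has no primitive component. For odd $n$ this holds by parity. For even $n$, the Zariski closure of the monodromy group is the orthogonal group, or the Weyl group $D_{n+3}$ in the case of two quadrics (see \cite[\S4.4]{Del}, \cite{Bea}). Neither preserves a cubic form. Hence for primitive $\sigma,\sigma'$ we have $\sigma\star\sigma'=\langle\sigma,\sigma'\rangle\,\xi$, where $\xi\in R$ is the non-zero class with $\langle\xi,a\rangle=\chi(a)$ for all $a\in R$.

Associativity gives $\langle\sigma,\sigma'\rangle\chi(\xi)\sigma''=\langle\sigma',\sigma''\rangle\chi(\xi)\sigma$. Taking $\sigma''$ independent of $\sigma$ shows that $\chi(\xi)=0$. As $a\star\xi=\chi(a)\xi$ for all $a\in R$, we get $\xi\star\xi=0$. So $\chi$ is not one of the reduced points of $\operatorname{Spec}R$, which means that $\chi(x)=0$. Also every primitive class is nilpotent. The result follows.
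\end{proof}

We call the last factor \emph{big}, and the others \emph{small}. We may regard $X$ as a very ample divisor in a smooth complete intersection of the first $r-1$ degrees, and its vanishing cohomology is then its primitive cohomology. So Theorem \ref{thm:fano} applies to the big factor.

\subsection{A monotone torus}

For the small factors we use a toric degeneration, in the spirit of \cite{NNU}. The answer is the Laurent polynomial of Givental and Hori--Vafa, as in \cite{EA} for hypersurfaces.

Name the homogeneous coordinates $z_0$, $z_{ij}$ (for $1\le i\le r$ and $1\le j\le d_i$), and $y_1,\ldots,y_{\iota-1}$. For general polynomials $g_i$ of degree $d_i$, define
\begin{equation}
X_t:=\Big\{\textstyle\prod_j z_{ij}=z_0^{d_i}+tg_i\ \text{ for all }i\Big\}.
\end{equation}
For small $t>0$ this is smooth, and symplectomorphic to $X$. Normalize the Fubini--Study form so that a line has area $1$. Let $\mathbb T\subset\CP N$ be the Lagrangian torus
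\begin{equation}
|z_0|^2=|z_{ij}|^2=\frac{1}{\iota\,(1+\sum_i d_i)},\qquad |y_k|^2=\frac1\iota ,
\end{equation}
and put $L_0:=\mathbb T\cap X_0$. This is a Lagrangian $n$-torus in the smooth locus of $X_0$.

A class $\beta\in H_2(\CP N,L_0)$ is determined by its intersection numbers $(n_0,m_{ij},l_k)$ with the coordinate hyperplanes. They satisfy $\sum_j m_{ij}=d_in_0$. The area of $\beta$ is $(n_0+\sum_k l_k)/\iota$.

The varieties $X_t$ converge smoothly to $X_0$ near $L_0$, so $L_0$ extends to a smooth family of Lagrangian tori $L_t\subset X_t$. Since $n\ge3$, we have $H_2(X_t,L_t)\cong H_2(\CP N,L_0)$. After moving $L_t$ by a small closed one-form, we may assume that all areas are independent of $t$. By adjunction, the Maslov index of $\beta$ in $X_t$ is $2(n_0+\sum_k l_k)$. So $L_t$ is monotone. We give it the translation-invariant spin structure.

The boundary of $\beta$ is recorded by the winding numbers $m_{ij}-n_0$ and $l_k-n_0$ of $z_{ij}/z_0$ and $y_k/z_0$. We write the corresponding function on the space of local systems as $\prod a_{ij}^{m_{ij}-n_0}\prod b_k^{l_k-n_0}$.

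\begin{proposition}\label{prop:pot}
For small $t>0$, the disc potential of $L_t$ is, up to an additive constant and an overall sign fixed by orientation conventions,
\begin{equation}\label{eqn:W}
W=\sum_{k=1}^{\iota-1}b_k+\frac1{b_1\cdots b_{\iota-1}}\prod_{i=1}^r\frac{(a_{i1}+\cdots+a_{id_i})^{d_i}}{a_{i1}\cdots a_{id_i}} .
\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth family of points $p_t\in L_t$. We count discs of Maslov index $2$ through $p_t$, using the integrable complex structure. We may ignore the class with $\partial\beta=0$, which only affects the constant. By positivity of intersections there are two kinds of class. In the first, one $l_k$ equals $1$ and all other intersection numbers vanish. In the second, $n_0=1$, $l=0$, and $m_{ij}\ge0$ with $\sum_jm_{ij}=d_i$. We must show that the count is $1$ for the first kind, and $\prod_i\big(d_i!/\prod_j m_{ij}!\big)$ for the second. We parametrize each disc by $\{|\zeta|\le1\}$, so that $1$ maps to $p_t$ and the unique zero of $y_k$, respectively $z_0$, is at the origin.

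\emph{The limit.} As $t\to0$, the discs converge to stable discs in $X_0$ with boundary on $L_0$. Their area $1/\iota$ is the least possible, and $\partial\beta\neq0$, so the limit has a single component. Its coordinates are Blaschke products. For the second kind of class, the equations of $X_0$ force $z_{ij}$ to be a constant multiple of $\zeta^{m_{ij}}$. So for either kind there is a unique possible limit $u_0$.

\emph{Discs in projective space.} Put $\varphi_i:=\prod_jz_{ij}/(z_0^{d_i}+tg_i)$. Near $\mathbb T$, take as holomorphic coordinates the $\varphi_i$, together with the affine coordinates other than the $z_{id_i}/z_0$. In these coordinates $X_t$ is $\{\varphi_1=\cdots=\varphi_r=1\}$. Let $\mathbb T_t$ be the product of $L_t$ with the circles $|\varphi_i|=1$. This is a totally real torus, and $\mathbb T_0=\mathbb T$.

Let $\cM_t$ be the space of discs in $(\CP N,\mathbb T_t)$ which are close to $u_0$ and parametrized as above. Discs with boundary on $\mathbb T$ are regular, with submersive boundary evaluation \cite{Cho04}. So the $\cM_t$ form a smooth family of manifolds. For a disc $u\in\cM_t$, the function $\varphi_i\circ u$ is meromorphic, has modulus $1$ on the boundary, and takes the value $1$ at $\zeta=1$. Hence $u$ lies in $X_t$ exactly when, for each $i$, the zeros of the numerator and of the denominator of $\varphi_i\circ u$ agree.

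For the first kind of class, $\cM_t$ is a point and there are no such zeros. This gives one disc.

For the second kind, let $P_{ij}$ be the monic polynomial of degree $m_{ij}$ whose roots are the zeros of $z_{ij}\circ u$. The coefficients of the $P_{ij}$ are coordinates on $\cM_0$, and hence on $\cM_t$ for small $t$. Let $Q_i$ be the monic polynomial of degree $d_i$ whose roots are the zeros of $(z_0^{d_i}+tg_i)\circ u$. Then $Q_i=\zeta^{d_i}+tR_i$, where $R_i$ depends smoothly on $(u,t)$. As $g_i$ is general, it does not vanish at $u_0(0)$, so $R_i$ has non-zero constant term at $(u_0,0)$. The discs in $X_t$ are the zeros of the map
\begin{equation}
\Phi_t:\cM_t\to\textstyle\bigoplus_i\C^{d_i},\qquad \Phi_t=\Big(\prod_jP_{ij}-\zeta^{d_i}-tR_i\Big)_i .
\end{equation}

\emph{The count.} Multiplication of monic polynomials of degrees $m_{i1},\ldots,m_{id_i}$ is a finite holomorphic map of degree $d_i!/\prod_jm_{ij}!$, under which $\zeta^{d_i}$ has a single preimage. So the local degree of $\Phi_t$ is the required number.

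At a zero of $\Phi_t$, the roots of $Q_i$ are separated by distances of order $t^{1/d_i}$. Hence the derivative of the $i$th multiplication map has an inverse of size $O(t^{-1+1/d_i})$. The derivative of $tR_i$ is $O(t)$. So $d\Phi_t$ is invertible and orientation-preserving at every zero, and the number of zeros equals the local degree.

\emph{Regularity and signs.} Consider the exact sequence of Riemann--Hilbert problems
\begin{equation}
0\to u^*TX_t\to u^*T\CP N\to\textstyle\bigoplus_iu^*\mathcal O(d_i)\to0,
\end{equation}
in which we require sections to vanish at $\zeta=1$. The second and third problems are surjective. After dividing by reparametrization, the map between their kernels is $d\Phi_t$. So the discs we have found are regular in $X_t$, and are cut out transversely by the point constraint. For translation-invariant spin structures, the orientations of these two kernels are the complex orientations given by the positions of the zeros \cite{Cho04}. So all discs count with the same sign.
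\end{proof}

\subsection{The small components}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
It remains to treat the small factors. The function \eqref{eqn:W} has a critical point at
\begin{equation}
a_{ij}=1,\qquad b_1=\cdots=b_{\iota-1}=b,
\end{equation}
for each solution of $b^\iota=D$, and the critical value is $\iota b$. When $\iota=1$ there are no variables $b_k$, and this is a single point with critical value $D$.

The critical point with $b>0$ is non-degenerate. Indeed $W$ has positive coefficients and its exponents span, so its Hessian in logarithmic coordinates is positive definite. The others are obtained from it by multiplying all $b_k$ by an $\iota$th root of unity, which rescales $W$. So they are non-degenerate too.

Equip $L_t$ with the local system given by one of these points. Its Floer cohomology is the Clifford algebra of a non-degenerate quadratic form \cite{Cho05,BC}. Such an algebra is intrinsically formal and smooth, and its even Hochschild cohomology has rank $1$ (see \cite[\S 6.1]{She16}).

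Choose a primitive idempotent $e$ which acts non-trivially on this object. By Proposition \ref{prop:auto}, Kontsevich's conjecture holds at $e$, and the torus split-generates $\cF_e$. The even part of $e\,QH^*(X)$ therefore has rank $1$, so this factor is small by Lemma \ref{lem:qh}. The $\iota$ local systems have distinct values of $w$, so they belong to distinct factors. Hence they account for all of the small factors.
\end{proof}

\end{document}
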